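\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Directed Planar Distance Oracles under Multiple Failures\\ in Almost Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a graph $G$, an $f$-failure distance sensitivity oracle (DSO) reports the exact distance from $u$ to $v$ after any set of at most $f$ vertices and edges is removed. Without failures, directed weighted planar graphs have distance oracles with $n^{1+o(1)}$ space and $n^{o(1)}$ query time [Charalampopoulos, Gawrychowski, Mozes, Weimann 2019]. With even one failure, the known oracles need $n^{2-o(1)}$ space for this query time, and about $\sqrt n$ query time for this space [Charalampopoulos, Mozes, Tebeka 2022].

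We close this gap. For all fixed $f$ and $\epsilon>0$, we give a deterministic $f$-failure DSO for directed real-weighted planar graphs with $O(n^{1+\epsilon})$ space and $2^{O(\sqrt{\log n\log\log n})}$ query time. Hence $n^{1+o(1)}$ space and $n^{o(1)}$ query time can be achieved together, which is almost optimal.

The oracle adapts the probing idea in the 3-fault replacement path algorithm of [Chi, Duan, Wang, Xie 2025] to make planar point location tolerate failures. We combine it with a decomposition of directed replacement paths into a constant number of stored paths.
\end{abstract}

\section{Introduction}

A distance oracle stores a graph so that the distance between two given vertices can be reported quickly. For directed weighted planar graphs with $n$ vertices, the optimal exponents are known: $n^{1+o(1)}$ space suffices for $n^{o(1)}$ query time~\cite{CGMW19}, and even for $\log^{2+o(1)}n$ query time~\cite{LP21}.

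In an \emph{$f$-failure distance sensitivity oracle} (DSO), a query also names a set $F$ of at most $f$ failed vertices and edges, and asks for the distance from $u$ to $v$ in $G-F$. The published exact oracles that apply to directed weighted planar graphs have the following bounds, where $f$ is constant and $\tO(\cdot)$ hides polylogarithmic factors.

\begin{itemize}
\item Oracles for general graphs give $\tO(n^2)$ space and $\tO(1)$ query time for one failure~\cite{DTCR08,BK09} and for two failures~\cite{DP09}.
\item For one failure, Baswana, Lath and Mehta~\cite{BLM12} obtain $\tO(n)$ space and $\tO(1)$ query time if the source is fixed. For all pairs they obtain $\tO(n^2/q)$ space and $\tO(q)$ query time, for $1\le q\le\sqrt n$.
\item For $f$ failures, Charalampopoulos, Mozes and Tebeka~\cite{CMT22} obtain $n^{f+1+o(1)}/q^{2f}$ space and $\tO(q)$ query time, for $1\le q\le\sqrt n$.
\end{itemize}

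So at subpolynomial query time, planarity has given no polynomial saving in space, even for one failure. Boneh et al.~\cite{BCGMW25} also draw attention to this gap between planar oracles with and without failures. Must failures force a polynomial trade-off between space and query time? We show that they do not.

\begin{theorem}\label{thm:main}
Fix an integer $f\ge1$ and $\epsilon>0$. Every directed planar graph with real weights and no negative cycle has an exact DSO for $f$ vertex and edge failures with $O(n^{1+\epsilon})$ space and $2^{O(\sqrt{\log n\log\log n})}$ query time. It can be constructed deterministically in $n^{O(f)}$ time.
\end{theorem}

The hidden constants depend only on $f$ and $\epsilon$. Letting $\epsilon$ tend to $0$ slowly enough gives:

\begin{corollary}
For every fixed $f$, such graphs have an exact $f$-failure DSO with $n^{1+o(1)}$ space and $n^{o(1)}$ query time.
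\end{corollary}

The constants come from Ramsey's theorem and are very large. We do not obtain polylogarithmic query time or almost linear construction time, both of which are known without failures~\cite{MP26}.

Our starting point is the 3-fault replacement path algorithm of Chi, Duan, Wang and Xie~\cite{CDWX25} for undirected graphs. To handle a failure at an unknown position on a path, they probe the middle of the path. A replacement path through the probe is easy to describe. Among the paths that avoid all probes so far, they compute a new candidate of a restricted shape, and show that the common part of the candidates shrinks geometrically. We use this idea for a different task: point location in a shortest path tree that depends on the failures, and so cannot be stored. We also follow their rule of discarding every candidate that lacks the form of a replacement path.

\paragraph{Other related work.}
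Cabello~\cite{Cab19} introduced Voronoi diagrams as a tool for distances in planar graphs. We borrow three ideas from the oracles that followed: centroid search in a dual tree~\cite{GMWW18}, advancing the source through a hierarchy of regions~\cite{CGMW19}, and locating a point among the subpaths that a tree leaves in a region~\cite{LP21}. Our vertex ranks are similar to the centers of~\cite{BK09}. Our deletion of vertices by digits is similar to replacement path coverings~\cite{WY13,KP21}.

For weaker queries in planar graphs, near-linear space and polylogarithmic query time are known. This holds for reachability under one failure~\cite{IKP21}, for approximate distances under one failure~\cite{BCGMW25}, and for approximate distances under several failures in undirected graphs~\cite{ACG12}. Exact DSOs for several edge failures in general undirected graphs appear in~\cite{DR22,DG24}, with at least quadratic space.

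\paragraph{Organization.}
Section~\ref{sec:prelim} sets up notation and the planar tools, and Section~\ref{sec:overview} outlines the construction. Section~\ref{sec:decomp} decomposes replacement paths, and Section~\ref{sec:handles} represents them compactly. Section~\ref{sec:prefix} gives the search structure based on probing. Section~\ref{sec:oracle} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and Assumptions}

We write $\pi_H(u,v)$ for the shortest path from $u$ to $v$ in $H$, $|P|$ for the length of a path $P$, and $P[x,y]$ for a subpath. The \emph{position} of a vertex on $P$ is the number of arcs before it. In a rooted tree $T$, the \emph{root path} $T[x]$ leads from the root to $x$. Space is counted in words, and a length occupies one word.

Using vertex potentials, we make all weights nonnegative. We delete loops and subdivide every arc. Then only vertex failures need to be considered, and the underlying undirected graph is simple. We extend it to a simple plane triangulation $\hat G$ on the same $n\ge4$ vertices. Paths of $G$ never use the added edges.

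We break ties by adding $\eta2^{-i}$ to the weight of the $i$-th arc, for an infinitesimal $\eta>0$. Weights are now positive, and different paths from one vertex have different lengths. This perturbation is used only in preprocessing, and the oracle stores unperturbed lengths.

Fix an integer constant $h$, to be chosen in Section~\ref{sec:oracle}, and let
\[
b=\lceil(2n)^{1/h}\rceil,\qquad \mu=\big\lceil2^{\sqrt{\log n\log\log n}}\big\rceil .
\]
The notations $O(\cdot)$ and $\tO(\cdot)$ hide the dependence on $f$ and $h$. Powers of $b$ are always shown.

\subsection{Replacement Paths}

A \emph{replacement path} is a path $\pi_{G-F}(u,v)$ with $|F|\le f$. Its subpaths are replacement paths for the same $F$.

\begin{observation}\label{obs:agree}
Let $P$ and $P'$ be shortest paths in $G-F$ and $G-F'$, both visiting $y$ before $z$. If $P[y,z]$ avoids $F'$ and $P'[y,z]$ avoids $F$, then $P[y,z]=P'[y,z]$.
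\end{observation}

Indeed, both subpaths equal $\pi_{G-F-F'}(y,z)$.

\subsection{Regions}

A \emph{region} $R$ is a set of faces of $\hat G$ that induces a connected subgraph $R^*$ of the dual. Let $E(R)$ be the set of edges with both faces in $R$. Let $W(R)$ be the set of vertices with all incident faces in $R$. We identify each edge with its dual edge.

Let $G_R$ be the planar dual of $R^*$. It arises from $\hat G$ by contracting all edges outside $E(R)$ and discarding those that become loops. Its edge set is $E(R)$, and its faces correspond to $R$ and have size at most $3$. Its vertices are those of $W(R)$ and some contracted vertices, called \emph{holes}.

\begin{theorem}[\cite{Mil86}]\label{thm:miller}
Consider a 2-connected plane graph with $s$ vertices, faces of bounded size, and nonnegative face weights, none exceeding $2/3$ of the total. It has a simple cycle of length $O(\sqrt s)$ with at most $2/3$ of the weight on each side, and one can be found in linear time.
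\end{theorem}

\begin{lemma}\label{lem:regions}
There are nested partitions of the faces into regions, at levels $0,\dots,h$, such that level $0$ has one region, level $h$ consists of single faces, and each region has $O(b)$ children and $O(\log n)$ holes. Let $Z(R)$ be the set of vertices of $W(R)$ that lie in $W(R')$ for no child $R'$. Then $\sum_R|Z(R)|^2=O(nb^2)$.
\end{lemma}

\begin{proof}
We first split a region with $s\ge2$ faces into two regions of at most $3s/4$ faces by cutting $O(\sqrt s)$ edges. Since $R^*$ has maximum degree $3$, for bounded $s$ we can split a spanning tree. Let $s$ be large. If some bridge of $R^*$ has at least $s/4$ nodes on each side, cut it.

Otherwise there is a 2-edge-connected component from which all other nodes hang, in parts of size less than $s/4$. This component is not a single node. So it is 2-connected, and each of its nodes carries at most one hanging part. Weight each node by one plus the size of its part, and apply Theorem~\ref{thm:miller} to the dual of the component, with edges subdivided to make it simple. A simple cycle in the dual is a cut with two connected sides, as required.

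Each side of a split lies, with the cut edges, in one face of the other side. Hence a split adds at most one hole to each side, and every region has $O(\log n)$ holes.

To get the children of a level-$i$ region $R$, split repeatedly until all parts have at most $b^{h-i-1}$ faces. This gives at most $4b$ parts and cuts $O(b\sqrt{|R|})$ edges. Every vertex of $Z(R)$ is an endpoint of a cut edge, and the sum follows.
\end{proof}

From now on, a region is one of this hierarchy. The sets $Z(R)$ partition the vertices. A path in $G[W(R)]$ that avoids $Z(R)$ lies in $G[W(R')]$ for a single child $R'$.

Choose a spanning tree $Y^*$ of the dual that contains a spanning tree of every $R^*$. The remaining edges form a spanning tree $Y$ of $\hat G$, and $Y\cap E(R)$ is a spanning tree of $G_R$. Fix a face $g_R$ in each region. For an edge set $P$ and a face $g\in R$, define
\[
\chi_R(P,g)=\text{the number of edges of $P$ on the path of $Y^*$ from $g_R$ to $g$, modulo $2$.}
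\]
This is additive under symmetric difference, depends only on $P\cap E(R)$, and vanishes on edges of $Y$. For a single edge it takes $O(1)$ time, by ancestor tests in $Y^*$. If $P$ has even degree at every vertex of $G_R$, then any path of $R^*$ from $g_R$ to $g$ gives the same parity.

\subsection{Point Location in a Cotree}\label{sec:location}

Let $T$ be a subtree of $G_R$. Root $Y\cap E(R)$ at a vertex of $T$, and add to $T$ the parent edge of every vertex outside $T$. The resulting spanning tree $T^+$ is the \emph{extension} of $T$. The other edges of $G_R$ form a spanning tree $T^*$ of $R^*$, the \emph{cotree}.

A \emph{side test} at a cotree edge $e$ decides which component of $T^*-e$ contains a face $g$. It amounts to computing $\chi_R(C_e,g)$, where $C_e$ is the cycle in $T^++e$. This cycle consists of $e$, edges of $Y$, and at most one path of $T$.

Suppose that $t\ge1$ edges of $G_R$ are \emph{marked}. The components of $T^+$ without its marked edges are the \emph{colors}. The \emph{skeleton} is the smallest subtree of $T^*$ containing all faces incident to marked edges. These faces and the branching nodes of the skeleton are its \emph{key nodes}. They cut it into $O(t)$ paths, the \emph{links}. A marked cotree edge is a link by itself.

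The \emph{projection} of a face is its nearest skeleton node in $T^*$. Its \emph{place} is the key node, or the interior of the link, that contains its projection.

\begin{lemma}\label{lem:location}
\leavevmode
\begin{enumerate}
\item[(1)] Along a link, the left endpoints of the edges have one color, and so do the right endpoints.
\item[(2)] The vertices of all faces with a given place have at most $3$ colors, called its \emph{palette}.
\item[(3)] With $O(t)$ space, the place of a face can be found by $O(\log n)$ side tests, at edges from a fixed set of size $O(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be an edge whose ends have different colors. If $e\in T^+$, it is marked. Otherwise $C_e$ contains a marked edge of $T^+$ and separates its two faces, so $e$ is on the skeleton.

Consider two consecutive edges of a link. The third edge of their common face, if there is one, is unmarked and off the skeleton. On each side, their endpoints coincide or are joined by this edge. This proves (1). It also shows that the interior faces of a link have only these two colors.

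No face off the skeleton has an edge with differently colored ends. So each subtree hanging from the skeleton has one color, which also occurs on the face from which it hangs. This proves (2).

For (3), use a centroid decomposition of the tree of key nodes and links. At each centroid, test its at most three skeleton edges.
\end{proof}

\section{Technical Overview}\label{sec:overview}

\subsection{Ideas of the oracle}

Each vertex has a dictionary of paths that start at it. A query traces the unknown path $Q=\pi_{G-F}(u,v)$ by repeatedly jumping to the end of the longest prefix found in a dictionary. We need the dictionaries to be small, the number of jumps to be constant, and each jump to have only $\mu^{O(1)}$ candidates. The query can then try all sequences of candidates.

For edge failures in undirected graphs, $Q$ consists of $f+1$ original shortest paths and $f$ edges~\cite{ABKCM02}. This is false for directed graphs and for vertex failures. We prove a substitute. One can assign few paths to each pair of vertices so that, among any $k$ vertices of $Q$, some two bound an assigned path. Here $k$ is a constant. As the $k$ vertices are arbitrary, it suffices to store the paths for pairs in a common set $Z(R)$.

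\subsection{Ideas of the prefix search}

If all replacement paths from a vertex formed one tree, we could color the tree by the longest dictionary prefix and look up $v$ with Lemma~\ref{lem:location}. They do not form a tree, so we grow one from them greedily, shortest prefixes first. Because its root paths are replacement paths, we can give them short descriptions, called \emph{handles}, which support the side tests.

If $Q$ is not in this tree, it is blocked by a shorter tree path through a failed vertex $x$. The blocked arc enters the subtree of $x$, so it lies on a path of the cotree. Near the ends of that path, point location gives the answer. The rest of the path splits into a few canonical pieces, and for each piece we recurse on the replacement paths blocked there.

Nothing so far stops $x$ from blocking $Q$ again and again. Here we use probing~\cite{CDWX25}. We put probes on the blocking path, and cut each path at its first probe after its dictionary prefix. Cutting is harmless, because the query can locate a probe just as it locates $v$. Later blocking paths cannot run through the probes, which forces their common part to shrink quickly. That common part always contains $x$, so the recursion is shallow.

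\section{Decomposing Replacement Paths}\label{sec:decomp}

This section does not use planarity. Let $G_0$ be any induced subgraph of $G$.

\begin{theorem}\label{thm:pairs}
There are constants $k,\kappa$ and a number $\Lambda=\tO(b^{f(f+3)})$ with the following property. We can choose a family $\cH(a,z)$ of at most $\Lambda$ induced subgraphs of $G_0$ for each pair $a,z$, and a family $\cH_F(a)$ of at most $\kappa$ induced subgraphs for each $a$ and each $F$ with $|F|\le f$. Among any $k$ vertices of a shortest path $Q$ of $G_0-F$, there are two, $a$ before $z$, such that
\[
Q[a,z]=\pi_H(a,z)\quad\text{for some }H\in\cH(a,z)\cap\cH_F(a).
\]
\end{theorem}

We call such a pair $(a,z)$ \emph{good}.

\subsection{The Families of Subgraphs}

For each induced subgraph $H$ that arises, we fix vertex ranks and heavy paths.

Let $\beta=\lceil4b\ln n\rceil$ and $U_0=V(H)$. Let $U_{j+1}\subseteq U_j$ be a greedy hitting set for the shortest paths of $H$ that have at least $\beta$ vertices in $U_j$. It is empty if $|U_j|<\beta$. Otherwise its size is at most $1+2|U_j|\ln n/\beta\le|U_j|/b$. Hence $U_h=\emptyset$. The \emph{rank} of a vertex is the largest $j$ for which it lies in $U_j$. On every shortest path of $H$, the maximum rank occurs fewer than $\beta$ times.

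We also fix a heavy path decomposition~\cite{ST83} of the shortest path trees from and to each vertex of $H$. A root path meets $O(\log n)$ heavy paths.

\begin{definition}
Let $x$ be a vertex of $P=\pi_H(a,z)$. Let $c_0$ be the first vertex of $P$ on the heavy path of $x$ in the tree of shortest paths to $z$. Let $c'_0$ be the last vertex of $P$ on the heavy path of $x$ in the tree of shortest paths from $a$. The \emph{anchors} of $(H,a,z,x)$ are the last vertex $c$ of maximum rank on $P[c_0,x]$, and the first vertex $c'$ of maximum rank on $P[x,c'_0]$.
\end{definition}

\begin{lemma}\label{lem:anchors}
\leavevmode
\begin{enumerate}
\item[(1)] For fixed $H,a,z$, the pair $(c,c')$ takes $\tO(b^2)$ values as $x$ varies.
\item[(2)] Fix $H$, $x$, and the ranks $\rho,\rho'$ of $c,c'$. Then $(c,c')$ is determined by $a$ alone, and also by $z$ alone.
\end{enumerate}
\end{lemma}

\begin{proof}
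There are $O(\log n)$ choices of $c_0$ and $h$ choices of $\rho$, and $c$ is among the first $\beta$ vertices of rank $\rho$ on $P[c_0,z]$. This gives the count for $c$.

The vertex $c$ is the last one of rank $\rho$ on $\pi_H(a,x)$, and this description does not involve $z$. It is also the first vertex of rank $\rho$ met by walking from $x$ away from the root, along the heavy path in the tree of $z$. This description does not involve $a$. The arguments for $c'$ are symmetric.
\end{proof}

Let $L=\pi_H(c,c')$, which contains $x$. Write positions on $L$ with $h$ digits in base $b$. For a set $J$ of at most $f+1$ digit indices, define $H\langle a,z,x,J\rangle$ by deleting from $H$ every vertex of $L$ whose position agrees with that of $x$ at all indices in $J$. In particular, $x$ is deleted.

Let $\cH(a,z)$ consist of the graphs obtained from $G_0$ by at most $f$ such steps, all with the given $a$ and $z$. By Lemma~\ref{lem:anchors}(1), each step has $\tO(b^{f+3})$ outcomes. This gives the bound $\Lambda$.

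Let $\cH_F(a)$ consist of the graphs obtained by at most $f$ steps with the given $a$, with $x\in F$, and with any $z$. By Lemma~\ref{lem:anchors}(2), each step has at most $fh^22^h$ outcomes. This gives the constant $\kappa$.

\subsection{Finding a Good Pair}

\begin{lemma}\label{lem:digits}
Let $L$ be a shortest path of $H$ containing $x\in F$, and let $Q$ be a shortest path of $H-F$. The vertices of $Q$ can be partitioned into at most $3h(f+1)+1$ subpaths, each with a set $J$ of at most $f+1$ indices, such that every vertex of $L$ on the subpath differs from $x$ at an index in $J$.
\end{lemma}

\begin{proof}
Label each vertex of $L-F$ by the most significant index at which its position differs from that of $x$. Consider one of the at most $f+1$ components of $L-F$. It lies on one side of $x$, so its labels are monotone. They divide it into at most $h$ intervals.

List the vertices of this component in the order in which $Q$ visits them. If the list moves forward along $L$ from $y$ to $z$, then $Q[y,z]=L[y,z]$, as both are shortest in $H-F$. So $z$ is the successor of $y$ on $L$. Since $Q$ is simple, the list moves to a later interval fewer than $h$ times, and always to the next interval. It therefore moves to an earlier interval fewer than $2h$ times.

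Cut $Q$ at each change of interval, for all components. Each resulting subpath meets each component in at most one interval. Let $J$ be the set of labels of these intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Let $k_f=2$. By Ramsey's theorem, choose $k_j$ so that every coloring of the pairs of a $k_j$-set with $fh^2$ colors has a monochromatic subset of size $(3h(f+1)+1)k_{j+1}$. Let $k=k_0$, and suppose that some $k$ vertices of $Q$ contain no good pair.

For $j=0,\dots,f$ we find a subset $A$ of $k_j$ of these vertices and a graph $H$ such that:
\begin{itemize}
\item $H$ contains the subpath of $Q$ spanned by $A$, and at most $f-j$ vertices of $F$;
\item for all $a$ before $z$ in $A$, the graph $H$ arises from $G_0$ by $j$ steps with this $a$ and $z$, and with $x\in F$.
\end{itemize}
For $j=0$ take $H=G_0$.

Given $A$ and $H$, every pair $a,z$ of $A$ has $\pi_H(a,z)\ne Q[a,z]$. So $\pi_H(a,z)$ is shorter than $Q[a,z]$ and contains some $x\in F$. For $j=f$ this is the desired contradiction.

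For $j<f$, color the pair by $x$ and the ranks of its anchors. Take a monochromatic subset $a_1,a_2,\dots$, in the order of $Q$. By Lemma~\ref{lem:anchors}(2), the pairs $(a_i,a_l)$, $(a_1,a_l)$ and $(a_1,a_2)$ have the same anchors. So all pairs of the subset define the same path $L$.

Apply Lemma~\ref{lem:digits} to the subpath of $Q$ spanned by $A$. One of the resulting subpaths contains $k_{j+1}$ of the vertices $a_i$. These form the new $A$. With the set $J$ of that subpath, the graph $H\langle a,z,x,J\rangle$ is the same for all pairs in the new $A$. It contains the subpath but not $x$.
\end{proof}

\subsection{Covering by Trees}

For handles we need the stored paths to be grouped into trees.

\begin{theorem}\label{thm:trees}
For each $Z\subseteq V(G_0)$ there is a family of out-trees in $G_0$ such that:
\begin{enumerate}
\item[(1)] Their roots and leaves are in $Z$, and their root paths are replacement paths.
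\item[(2)] In total they contain $O(b\Lambda|Z|^2)$ occurrences of vertices of $Z$.
\item[(3)] Every replacement path that lies in $G_0$ is a concatenation of $O(1)$ paths. Each is a root path ending in $Z$, or has no inner vertex in $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $a\in Z$ and a graph $H$, let $Z_{a,H}=\{z\in Z:H\in\cH(a,z)\}$. These sets have total size at most $\Lambda|Z|^2$. Let $\delta=1/(2bk^2\kappa)$.

For $z\in Z\setminus\{a\}$, call $\pi_H(a,z)$ \emph{dense} if it is a replacement path and, in every suffix not containing $a$, at least a $\delta$ fraction of the vertices of $Z$ are in $Z_{a,H}$. Let $T_{a,H}$ be the union of the dense paths, if there are any. It is part of a shortest path tree. When its paths are added one at a time, each adds a suffix. So it has at most $|Z_{a,H}|/\delta$ vertices of $Z$ other than $a$. This proves (1) and (2).

Let $Q$ be a replacement path in $G_0$ for $F$, with $s\ge2$ vertices in $Z$. Divide these vertices into consecutive chunks of size $\lceil s/b\rceil$, where the last chunk may be smaller. Two chunks are \emph{joined} if a dense subpath of $Q$ leads from the first to the second.

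We claim that among any $k$ full chunks, two are joined. Choose a random vertex from each. Some pair is always good, so for some two chunks at least a $1/k^2$ fraction of the pairs are good. Hence there are $a$ in the first chunk, $H\in\cH_F(a)$, and at least $2\delta s$ \emph{witnesses} $z$ in the second chunk with $z\in Z_{a,H}$ and $Q[a,z]=\pi_H(a,z)$.

Walk along $Q$ from $a$, starting with score $0$. Subtract $\delta$ at each further vertex of $Z$, and add $1$ at each witness. The score is positive at the last witness, so it first attains its maximum at a witness $z$. Every suffix of $Q[a,z]$ has nonnegative total. Thus $Q[a,z]$ is dense, which proves the claim.

Start at the first chunk. Repeatedly move to the farthest later chunk joined to the current one, or to the next chunk if there is none. Visited chunks at least two moves apart are not joined, so at most $2k$ chunks are visited. Each move is covered by a dense path, or by a subpath between consecutive vertices of $Z$. Recurse on the subpath spanned by each visited chunk. After $h$ rounds, the chunks are single vertices.

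So $O(1)$ root paths and $O(1)$ paths without inner vertices in $Z$ cover $Q$. Take a minimal cover, and shorten each path so that it ends where the next begins. This gives (3).
\end{proof}

\section{Handles for Replacement Paths}\label{sec:handles}

\begin{theorem}\label{thm:handles}
There is a structure of $\tO(nb^5\Lambda)$ space with the following property. For each region $R$, every replacement path $P$ in $G[W(R)]$ has a \emph{handle} of $O(b)$ words. Given the handle, in $\tO(1)$ time we can
\begin{enumerate}
\item[(1)] compute $\chi_R(P,g)$ for a face $g\in R$;
\item[(2)] find the position of a vertex $x$ on $P$, or report that $x\notin P$.
\end{enumerate}
\end{theorem}

At level $0$ this applies to every replacement path. We prove the theorem from level $h$ upward. At level $h$ the set $W(R)$ is empty. So fix $R$, and assume the theorem for its children. Each face and each vertex records the regions $R$ or sets $W(R)$ that contain it.

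\subsection{Preprocessing}

Take the trees of Theorem~\ref{thm:trees} for $G_0=G[W(R)]$ and $Z=Z(R)$. Let $T$ be one of them, with root $a$ and with $t$ vertices in $Z$. Mark the edges of $T$ that are incident to a vertex of $Z$ or to a vertex with at least two children. There are $O(t)$ such edges.

Deleting the marked edges leaves the vertices of $Z$ and $O(t)$ directed paths, called \emph{segments}. A segment may be a single vertex. Each segment is a replacement path in some $G[W(R')]$, and we store its handle. We also store the depth and preorder interval in $T$ of each vertex of $Z$ and of the top of each segment.

Now let $R'$ be a child such that $T$ has an edge in $E(R')$. Contraction maps $T$ to a connected subgraph of $G_{R'}$, and maps the vertices of $Z$ to holes. Choose a spanning tree $T'$ of this subgraph that contains all edges of $T$ with both ends in $W(R')$. Every other edge of $T$ in $E(R')$ has an end in $Z$, so it is marked.

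A path of $T'$ visits each of the $O(\log n)$ holes at most once. Between holes it runs in $T$, first up and then down. So it consists of $O(\log n)$ single edges and replacement paths in $G[W(R')]$. By storing their handles, we can evaluate $\chi_{R'}$ on it. We store three things for the pair $T,R'$.
\begin{itemize}
\item The structure of Lemma~\ref{lem:location} for $T'$ and the marked edges in $E(R')$, with handles for its side tests. Each color contains at most one segment, which we record.
\item For each vertex $z\in Z$ of $T$, handles for the path $N_z$ of $T'$ between the holes containing $a$ and $z$.
\item A counting structure. Root the cotree of $T'$ at $g_{R'}$. Each edge of $T$ that is a cotree edge defines a rectangle: the preorder interval below it in $T$, times the preorder interval below it in the cotree. A range tree of size $\tO(t)$ counts the rectangles containing a given point in $\tO(1)$ time. For each place we store the preorder number of one of its skeleton faces.
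\end{itemize}

The handle of $P$ lists the $O(1)$ parts given by Theorem~\ref{thm:trees}(3), with their starting positions. A root path is given by its tree and last vertex. Any other part consists of at most two explicit vertices and arcs at its ends, and a path in some $G[W(R')]$, whose handle we include. We also include the bit $\chi_R(P,g_{R'})$ for every child $R'$. Since there are $h$ levels, a handle takes $O(b)$ words.

\subsection{Answering Queries}

\paragraph{Parity.}
Let $R'$ be the child containing $g$. Modulo $2$,
\[
\chi_R(P,g)=\chi_R(P,g_{R'})+\chi_{R'}(P,g).
\]
The first term is stored, and we sum the second over the parts of $P$. A part without edges in $E(R')$ contributes $0$. Single arcs and paths in $G[W(R')]$ are evaluated directly.

It remains to treat a root path $T[z]$. Its edges in $E(R')$ form a walk in $G_{R'}$ between the ends of $N_z$. So their symmetric difference with $N_z$ has even degrees, and its parity can be measured along the cotree. As $N_z$ has no cotree edge,
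\[
\chi_{R'}(T[z],g)=\chi_{R'}(N_z,g)+\#\{\text{edges of $T[z]$ on the cotree path from $g_{R'}$ to $g$}\}.
\]
Find the place of $g$. In the cotree, no marked edge separates $g$ from the face stored for that place. So we may replace $g$ by this face in the count, which is then one rectangle query.

\paragraph{Position.}
Again only a root path $T[z]$ needs attention. If $x\notin W(R)$, it is not on the path. If $x\in Z$, use its stored interval and depth, if it has any.

Otherwise $x\in W(R')$ for a child $R'$. Find the place of a face incident to $x$. Its palette gives at most three segments that could contain $x$, and we query their handles. If one of them contains $x$, we learn the depth of $x$ in $T$. In that case $x\in T[z]$ exactly when the top of this segment is an ancestor of $z$.

\paragraph{Time and space analysis.}
A query makes $O(\log^2n)$ queries to handles of the next level, so it takes $\log^{O(h)}n$ time. By Lemma~\ref{lem:regions} and Theorem~\ref{thm:trees}, the values $t$ sum to $O(nb^3\Lambda)$ over all regions and trees. Each tree stores $\tO(t)$ handles for each of $O(b)$ children. The total space is $\tO(nb^5\Lambda)$, which proves Theorem~\ref{thm:handles}.

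\section{Prefix Search under Failures}\label{sec:prefix}

Fix a vertex $a$. A \emph{dictionary} $\cD$ is a set of replacement paths that start at $a$, including the trivial path. In this section a \emph{query} is a pair $\sigma=(v,F)$ for which $Q_\sigma=\pi_{G-F}(a,v)$ exists. Its \emph{stem} $S_\sigma$ is the longest prefix of $Q_\sigma$ in $\cD$.

\begin{theorem}\label{thm:prefix}
Given the structure of Theorem~\ref{thm:handles}, a dictionary can be stored in $|\cD|\,b\,\mu^{O(1)}$ additional space so that, for any query $\sigma$, we can list in $\mu^{O(1)}$ time some members of $\cD$ that include $S_\sigma$.
\end{theorem}

The time bound also holds when $v$ is unreachable, in which case the list is arbitrary.

\subsection{Oracle Build-up}

The structure is a search tree. Each node has a set of queries, used only in preprocessing, and a set of vertices called \emph{probes}. The root has all queries and no probes. A child has a subset of the queries of its parent, and a superset of its probes. We describe one node. Let $t$ be the number of distinct stems of its queries.

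\paragraph{The greedy tree.}
The \emph{trimmed path} of $\sigma$ is the prefix of $Q_\sigma$ that ends at the first probe strictly after $S_\sigma$. If there is no such probe, it is all of $Q_\sigma$. The \emph{tail} of $\sigma$ consists of the vertices of the trimmed path after $S_\sigma$, except for a final probe. Thus a tail contains no probes.

Scan the distinct prefixes of all trimmed paths in order of length. Accept the trivial path. Accept any other prefix if the prefix with one arc fewer was accepted, and no accepted prefix has the same last vertex. The accepted prefixes are the root paths of a tree $T$. They are all replacement paths. Extend $T$ to a spanning tree $T^+$ of $\hat G$, rooted at $a$, with cotree $T^*$.

If the trimmed path of $\sigma=(v,F)$ is not accepted, let $(p,q)$ be the last arc of its shortest rejected prefix. We say that $\sigma$ is \emph{blocked} at $(p,q)$. Then
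\[
Q_\sigma[a,p]=T[p],\qquad q\in T,\qquad |T[q]|<|Q_\sigma[a,q]|,
\]
and $(p,q)$ is a cotree edge. The path $T[q]$ must meet $F$. Its first vertex $x$ in $F$ is the \emph{culprit} of $\sigma$. Note that $x\ne q$ and $x\notin T[p]$.

\begin{lemma}\label{lem:gap}
If $x$ is the culprit of $\sigma$, then the vertices of $T[x]$ that lie on $S_\sigma$ form a proper prefix of $T[x]$.
\end{lemma}

\begin{proof}
Let $w$ lie on both $T[x]$ and $Q_\sigma$. Then $w\ne x$, so $T[w]$ avoids $F$. Hence
\[
|Q_\sigma[a,w]|\le|T[w]|<|T[q]|<|Q_\sigma[a,q]|,
\]
and $w$ lies on $Q_\sigma[a,p]=T[p]$. So $Q_\sigma$ meets $T[x]$ exactly in their common prefix. The same then holds for its prefix $S_\sigma$.
\end{proof}

\paragraph{Colors.}
For each nontrivial accepted stem, mark its last edge. For each rejected stem, mark the last edge of its shortest rejected prefix. All queries with that stem are blocked at this edge. Also mark one arbitrary cotree edge, so that the skeleton is nonempty.

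The top vertex of each color is $a$ or the end of an accepted stem. We name the color by the trivial path or by that stem. Since $S_\sigma$ is the longest prefix of $Q_\sigma$ in $\cD$, we get:

\begin{observation}\label{obs:color}
An accepted prefix of $Q_\sigma$ that contains $S_\sigma$ ends at a vertex of color $S_\sigma$.
\end{observation}

We store the probes, the palettes, and the structure of Lemma~\ref{lem:location}. For each edge used in its side tests, we store the paths in $T^+$ from $a$ to both ends. Each of these is a root path of $T$, given by a handle, followed by a path of $Y$. So the place of a given face can be found in $\tO(1)$ time.

For $x\ne a$, the edges leaving the subtree of $x$ in $T^+$ form a simple cycle in the dual. Without the parent edge of $x$, they form a cotree path $\gamma_x$. We direct it so that the subtree is on its left. Its ends are the two faces at the parent edge, called the \emph{gates} of $x$. If $\sigma$ is blocked at $(p,q)$ with culprit $x$, then this edge is on $\gamma_x$, with $q$ on the left.

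The parent edge of $x$ is not stored, but we can still locate its faces.

\begin{lemma}\label{lem:gates}
Given $x\ne a$, the places of the first and the last gate of $x$ can be found in $\tO(1)$ time.
\end{lemma}

\begin{proof}
It suffices to simulate a side test at a stored edge $e$. Position queries, and ancestor tests in $Y$, tell us which ends of $e$ are in the subtree of $x$. If exactly one is, then $e\in\gamma_x$ and we know its direction on $\gamma_x$. This gives the side of each gate.

Otherwise both gates are on the same side of $e$. If $x$ is not on $C_e$, all faces at $x$ are on that side, and we test any one of them. If $x$ is on $C_e$, it is the lowest common ancestor of the ends of $e$. We store this vertex and its answer with $e$.
\end{proof}

\paragraph{Children.}
Decompose the tree of key nodes and links into heavy paths. The dyadic intervals of these paths and the single links, each in both directions, are the \emph{canonical paths}. Each link is in $O(\log n)$ of them. Every directed path of links splits into $O(\log^2n)$ of them, which can be found in $\tO(1)$ time.

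Let $\Gamma$ be a canonical path with an edge whose left endpoint is in $T$. Choose one such endpoint $q_\Gamma$, and store a handle of the \emph{spine} $T[q_\Gamma]$. If $\Gamma$ is a directed subpath of $\gamma_x$, then $x$ is on the spine.

The children are indexed by pairs $(\Gamma,I)$, where $I$ is a dyadic interval of positions on the spine. A blocked query $\sigma$ with culprit $x$ belongs to the child $(\Gamma,I)$ if:
\begin{itemize}
\item $\Gamma$ is a directed subpath of $\gamma_x$ and contains the arc at which $\sigma$ is blocked; and
\item $I$ is the largest dyadic interval that contains the position of $x$ and no position of a vertex of $S_\sigma$.
\end{itemize}
Children without queries are omitted.

\paragraph{Probes.}
Choose a query $(v_\Gamma,F_\Gamma)$ of the current node whose trimmed path begins with the spine. The \emph{track} $\ell$ of the child $(\Gamma,I)$ is the part of the spine in the tail of this query. It may be empty. It is a shortest path in $G-F_\Gamma$, and it contains no probe of the current node.

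The child gets all vertices of $F_\Gamma$ as new probes. Also, for each subset of the tracks of its proper ancestors, including the empty subset, let $X$ be the set of vertices of $\ell$ that lie on all tracks in the subset. If $X\ne\emptyset$, every $\lceil|X|/\mu\rceil$-th vertex of $X$ along $\ell$ becomes a probe. This adds at most $\mu$ probes per subset. Afterwards, a subpath of $\ell$ without probes has at most $|X|/\mu$ vertices of $X$.

\subsection{Depth of the Recursion}

\begin{lemma}\label{lem:depth}
The search tree has depth $\Delta=O(\log n/\log\mu)$.
\end{lemma}

\begin{proof}
Take a node and one of its queries $\sigma=(v,F)$. This query is blocked at every proper ancestor of the node. Fix $x\in F$, and consider the steps down the search tree at which $x$ is the culprit of $\sigma$. It suffices to bound their number.

After the first such step, no stem contains $x$, by the choice of $I$. Consider a later such step, where $\sigma$ is blocked at $(p,q)$. The vertex $x$ lies before the end of $T[q]$, which is a prefix of a trimmed path. As $x$ is in no stem, it is not a probe. It lies on the spine, and therefore on the track.

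Let $\ell_1,\ell_2,\dots$ be the tracks of these later steps, and let $F_1,F_2,\dots$ be the corresponding sets $F_\Gamma$. Let $X_j$ be the set of vertices common to $\ell_1,\dots,\ell_j$. Every $X_j$ contains $x$. We show that
\begin{equation}\label{eq:shrink}
|X_{j+2}|\le(2f+1)(f+1)\,|X_j|/\mu ,
\end{equation}
which proves the lemma.

The probes that exist just after step $i$ cut $\ell_i$ into \emph{blocks}, each with at most $|X_i|/\mu$ vertices of $X_i$. A later track $\ell_l$ avoids these probes, and in particular it avoids $F_i$. Observation~\ref{obs:agree} therefore gives:
\begin{itemize}
\item[$(*)$] Let $i<l$. If $y$ precedes $z$ on both $\ell_i$ and $\ell_l$, and $\ell_i[y,z]$ avoids $F_l$, then $y$ and $z$ are in the same block of $\ell_i$.
\end{itemize}

Classify the vertices of $X_{j+2}$ by their component in $\ell_j-F_{j+1}-F_{j+2}$ and their component in $\ell_{j+1}-F_{j+2}$. There are at most $(2f+1)(f+1)$ classes.

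Let $y,z$ be in one class and in different blocks of $\ell_j$, with $y$ first on $\ell_j$. By $(*)$, $z$ precedes $y$ on both $\ell_{j+1}$ and $\ell_{j+2}$. By $(*)$ again, they are in the same block of $\ell_{j+1}$.

So if a class meets two blocks of $\ell_j$, the whole class lies in one block of $\ell_{j+1}$. Otherwise it lies in one block of $\ell_j$. In both cases it has at most $|X_j|/\mu$ vertices, and \eqref{eq:shrink} follows.
\end{proof}

\subsection{The Algorithm}

Given $\sigma=(v,F)$, start at the root. At each visited node, do the following.
\begin{itemize}
\item Find the places of a face at $v$, of a face at each probe, and of both gates of each $x\in F$. Output their palettes.
\item For each $x\in F$, the places of its gates determine the directed path of links that lie entirely on $\gamma_x$. Split it into canonical paths. For each such $\Gamma$ that has a spine, find the position of $x$ on the spine. Visit every child $(\Gamma,I)$ for which $I$ contains this position.
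\end{itemize}

\paragraph{Correctness.}
Suppose that $\sigma$ belongs to a visited node. We show that $S_\sigma$ is output there, or that $\sigma$ belongs to a visited child. This suffices, since $\sigma$ belongs to the root and the depth is finite.

\medskip\noindent\textbf{CASE 1:} $\sigma$ is not blocked. Its trimmed path is accepted, and it ends at $v$ or at a probe. By Observation~\ref{obs:color}, that vertex has color $S_\sigma$.

\medskip
In the other cases $\sigma$ is blocked at an edge $e=(p,q)$ of $\gamma_x$, where $x$ is its culprit. If $e$ is unmarked, then $S_\sigma$ is accepted, and $p$ has color $S_\sigma$.

\medskip\noindent\textbf{CASE 2:} $e$ is off the skeleton. Then it is unmarked. The component of $T^*-e$ without the skeleton contains a gate of $x$ and a face at $p$. These two faces have the same projection, so $S_\sigma$ is output.

\medskip\noindent\textbf{CASE 3:} $e$ is on a link that is only partly on $\gamma_x$. This link has at least two edges, so $e$ is unmarked. A gate of $x$ projects to the interior of the link. By Lemma~\ref{lem:location}(1), the palette of that place contains the color of $p$.

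\medskip\noindent\textbf{CASE 4:} $e$ is on a link that is entirely on $\gamma_x$. Then one of the canonical paths $\Gamma$ used for $x$ contains $e$. So $\sigma$ belongs to one of the visited children $(\Gamma,I)$.

\paragraph{Time and space analysis.}
By Lemma~\ref{lem:depth}, $(\log n)^{O(\Delta)}=\mu^{O(1)}$. A node has at most $(\mu+f)2^\Delta=\mu^{O(1)}$ probes. The algorithm visits $O(\log^3n)$ children of each visited node, so it takes $\mu^{O(1)}$ time.

For the space, consider a node with $t$ stems. Count the pairs of a directed link and a stem such that some query with this stem is blocked on this link, with the head of the arc on the left. A rejected stem is in one pair. An accepted stem must be the color on the right of the link. So there are $O(t)$ pairs, and hence $O(t\log n)$ such pairs of a canonical path $\Gamma$ and a stem $S$.

Fix $\Gamma$ and $S$. By Lemma~\ref{lem:gap}, the culprit always lies in the first maximal run of spine vertices that are not on $S$. This run depends only on $\Gamma$ and $S$, so only $O(\log n)$ intervals $I$ occur.

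Thus the numbers of stems in the children sum to $O(t\log^2n)$. Over the whole search tree they sum to $|\cD|\mu^{O(1)}$. A node stores $O(t)$ handles, $\tO(t)$ further words, and its probes. This proves Theorem~\ref{thm:prefix}.

\section{Almost Optimal Planar DSO}\label{sec:oracle}

For each region $R$, apply Theorem~\ref{thm:pairs} to $G_0=G[W(R)]$. Each vertex $a\in Z(R)$ gets two dictionaries.
\begin{itemize}
\item The \emph{long} dictionary has the paths $\pi_H(a,z)$ for $z\in Z(R)$ and $H\in\cH(a,z)$.
\item The \emph{short} dictionary has the arcs leaving $a$.
\end{itemize}
In both we keep only replacement paths, and we add the trivial path. We store the length, the last vertex and a level-$0$ handle of each member. We build the structure of Theorem~\ref{thm:prefix} for each dictionary.

Let $Q=\pi_{G-F}(u,v)$. A \emph{jump} from $a\in Q$ chooses one of the two dictionaries of $a$, and moves to the end of the longest prefix of $Q[a,v]$ in it. For $a\ne v$, a short jump advances by exactly one arc.

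\begin{lemma}\label{lem:jumps}
For a constant $\lambda$, there is a sequence of at most $\lambda$ jumps from $u$ to $v$.
\end{lemma}

\begin{proof}
Let $R$ be a region of level $i$, and let $P$ be a maximal subpath of $Q$ in $G[W(R)]$. We show that $\lambda_i$ jumps lead from the first vertex of $P$ to the last, where $\lambda_h=0$ and $\lambda_i=(2k+1)(\lambda_{i+1}+2)$. We then take $\lambda=\lambda_0$.

The components of $P-Z(R)$ are maximal subpaths of $Q$ for children of $R$. So at most $\lambda_{i+1}+2$ jumps lead from the start of $P$, or from a vertex of $Z(R)$, to the next vertex of $Z(R)$ on $P$. If there is no next one, they lead to the end of $P$.

At a vertex of $Z(R)$, make a long jump if it advances. It ends in $Z(R)$, and it stays on $P$ because $P$ is maximal. Otherwise move on as just described.

If two visited vertices of $Z(R)$ are at least two moves apart, they are not a good pair, since the long jump from the first would have reached the second. By Theorem~\ref{thm:pairs}, at most $2k$ vertices of $Z(R)$ are visited.
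\end{proof}

To answer a query $(u,v,F)$, return $\infty$ if $u$ or $v$ has failed. Otherwise run a recursive search of depth $\lambda$ from $u$. At a vertex $a\ne v$, query both of its dictionaries with $(v,F)$. Use the handles to discard every listed path that meets $F$, and recurse from the end of each remaining path. Return the least total length of a sequence that reaches $v$, or $\infty$ if there is none.

\paragraph{Correctness.}
Every sequence considered is a walk in $G-F$, so the answer is at least the distance. For each $a\in Q$ we have $Q[a,v]=\pi_{G-F}(a,v)$. By Theorem~\ref{thm:prefix}, both jumps from $a$ are therefore listed, and neither is discarded. By Lemma~\ref{lem:jumps}, one of the sequences considered is $Q$.

\paragraph{Time and space analysis.}
Each call takes $\mu^{O(1)}$ time and makes $\mu^{O(1)}$ further calls. Since $\lambda$ is constant, the query time is $2^{O(\sqrt{\log n\log\log n})}$.

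By Lemma~\ref{lem:regions}, the dictionaries have $O(nb^2\Lambda)$ members in total. By Theorems~\ref{thm:handles} and~\ref{thm:prefix}, the space is
\[
\tO(nb^5\Lambda)+nb^3\Lambda\,\mu^{O(1)}\le n^{1+(f+3)^2/h+o(1)} .
\]
For $h=\lceil2(f+3)^2/\epsilon\rceil$ this is $O(n^{1+\epsilon})$.

For preprocessing, assume $\epsilon\le1$ and list the replacement paths of all $O(n^{f+2})$ queries. Each construction above is then deterministic and takes time polynomial in the size of this list. This completes the proof of Theorem~\ref{thm:main}.

\end{document}
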